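\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathrm U}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathscr R}
\newcommand{\Cj}{\mathsf C}
\newcommand{\String}{\mathscr S\mathrm{tring}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
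\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{The representations of the string 2-group\\ on the hyperfinite type III$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the unitary representations of non-zero level of the string 2-group on the hyperfinite type III$_1$ factor. No outerness, smoothness or positive energy condition is imposed. It follows that the stringor representation of $\String(d)$ is the only one of level one, unless $d$ is divisible by $16$, in which case there are exactly two more.
\end{abstract}

\tableofcontents

\section{Introduction}

The string 2-group $\String(d)$, $d\geq 5$, is a central extension of $\Spin(d)$ by $\mathscr B\U(1)$, and it plays the role in string geometry that the spin group plays in spin geometry. The spinor representation owes its place in spin geometry to a uniqueness theorem: a complex Clifford algebra has one or two irreducible modules, according to the parity of $d$.

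Building on ideas of Stolz and Teichner \cite{ST}, Kristel, Ludewig and Waldorf \cite{KLW} constructed a unitary representation of $\String(d)$ on the hyperfinite type III$_1$ factor $A$. They called it the \emph{stringor representation} and proposed it as the categorified spinor representation. Their construction uses a particular Fock space. It does not tell whether the result is distinguished among all representations, or which other representations exist.

In this paper we answer both questions. We work with the string 2-group $\String(G)$ of any compact, simple and simply connected Lie group $G$. A representation $\RR$ on a factor $M$ has two evident invariants. The first is its \emph{level} $k\in\Z$, the character by which $\U(1)$ acts. The second is its \emph{inner part} $Z_\RR$, the kernel of the induced homomorphism $\pi_0\RR:G\to\Out(M)$. Representations of level zero do not see the extension, and we do not consider them.

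We normalize the invariant inner product on $\g$ so that the shortest non-zero vectors $X$ with $\exp(2\pi X)=e$ satisfy $\langle X,X\rangle=2$. A central subgroup $Z\subseteq G$ is called \emph{$k$-admissible} if $k\langle X,X\rangle\in2\Z$ whenever $\exp(2\pi X)\in Z$.

\begin{theorem}\label{main}
Let $k\neq0$. The map $\RR\mapsto Z_\RR$ is a bijection from the set of equivalence classes of unitary representations of $\String(G)$ of level $k$ on $A$ to the set of $k$-admissible subgroups of the center of $G$.
\end{theorem}

\begin{corollary}\label{stringor}
Let $d\geq5$. If $d$ is not divisible by $16$, every unitary representation of $\String(d)$ of level one on $A$ is equivalent to the stringor representation. If $d$ is divisible by $16$, there are exactly two further equivalence classes, one for each half-spin quotient of $\Spin(d)$.
\end{corollary}

Theorem~\ref{main} has a counterpart that does not mention 2-groups. A \emph{$K$-kernel} on a factor $M$ is an injective homomorphism $K\to\Out(M)$ with a Borel lift. It has an obstruction class in $\mathrm H^3(K,\U(1))$ \cite{Sut}.

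\begin{theorem}\label{kernels}
Let $K$ be a compact connected Lie group with simple Lie algebra. Any two $K$-kernels on $A$ with the same non-zero obstruction are conjugate.
\end{theorem}

For countable amenable groups and the hyperfinite II$_1$ factor, kernels were classified by Connes, Jones and Ocneanu \cite{Con77,Jon,Ocn}. For compact groups the existence problem is solved. Wassermann realized every obstruction, see \cite[\S2.1]{Nis}, and Bischoff and Karmakar computed the obstructions of the kernels coming from loop groups \cite{BK}. The uniqueness theorems in the literature for non-abelian compact connected groups require the obstruction to vanish, and they assume a strong form of outerness. Masuda and Tomatsu classified minimal actions by passing to the crossed product \cite{MT07,MT10}, and Nishihara treated Rohlin actions and strictly outer cocycle actions \cite{Nis}. If the obstruction is non-zero, there is neither a crossed product nor a fixed point algebra.

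Our main step is Theorem~\ref{strict}: at non-zero level, strict outerness is automatic. This holds on every type III$_1$ factor, hyperfinite or not, and jointly with the trace-scaling flow on the core. We replace the relative commutant in the missing crossed product by a space of intertwiners supported near the identity, which is an algebra up to the associator (Section~\ref{sec:local}). The level forces the conjugation invariant intertwiners to be scalars. If there were non-scalar intertwiners arbitrarily close to the identity, rescaling would produce a non-trivial spectrum in $\g^*$ that is both discrete and invariant under the coadjoint action, which is impossible (Section~\ref{sec:outer}). From strict outerness we derive the Rohlin property (Section~\ref{sec:rohlin}), and the classification follows by an intertwining argument.

Several ingredients are adapted from earlier work. The identity in Lemma~\ref{invariant} is an anomalous version of the one behind the Connes--Takesaki relative commutant theorem \cite{CT} and the resonance theorem of Houdayer and Marrakchi \cite{HM}. For genuine actions, the approach to the Rohlin property through equivariant bimodules appears in \cite{HM}, and the passage from vectors to bounded operators in Lemma~\ref{central} is in the spirit of \cite{Mar}. The appendix follows the method of Evans and Kishimoto \cite{EK}, as developed in \cite{MT16,Nis}; see \cite{GS} for anomalous actions of finite groups on C$^*$-algebras.

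\section{Representations and kernels}\label{sec:reps}

All von Neumann algebras other than ultrapowers have separable predual. The groups $\U(M)$ and $\Aut(M)$ carry their usual Polish topologies.

We use the model of $\String(G)$ from \cite{BCSS,KLW}. Let $P$ be the group of smooth paths $[0,\pi]\to G$ that start at $e$ and are flat at both ends. Let $\Omega\subseteq P$ be the subgroup of loops, and let $H\to\Omega$ be the restriction of a basic central extension of $LG$. Then $\String(G)$ is the crossed module $\partial:H\to P$, whose action we write as ${}^\gamma\Phi$. The induced action of the Lie algebra $P\g$ on $\mathfrak h=\Omega\g\oplus\R$ is
\begin{equation}\label{lieaction}
Y\cdot(Z,a)=([Y,Z],b_0(Y,Z)),\qquad b_0(Y,Z)=\nu\int_0^\pi\langle Y',Z\rangle ,
\end{equation}
for a real constant $\nu\neq0$ \cite[\S4.2]{PS}.

\begin{definition}
A \emph{unitary representation} $\RR$ of $\String(G)$ on a factor $M$ is a pair of continuous homomorphisms $R_0:P\to\Aut(M)$ and $R_1:H\to\U(M)$ such that
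\[
R_0(\partial\Phi)=\Ad R_1(\Phi),\qquad R_1({}^\gamma\Phi)=R_0(\gamma)(R_1(\Phi)).
\]
It has \emph{level} $k$ if $R_1(z)=z^k$ for $z\in\U(1)$. Two representations $\RR,\RR'$ on $M$ are \emph{equivalent} if, after transporting $\RR$ by an automorphism of $M$, there is a continuous map $w:P\to\U(M)$ with
\[
w_{\gamma\eta}=w_\gamma R_0(\gamma)(w_\eta),\qquad R_0'(\gamma)=\Ad w_\gamma\circ R_0(\gamma),\qquad R_1'(\Phi)=w_{\partial\Phi}R_1(\Phi).
\]
\end{definition}

The first notion is that of \cite{KLW}. The map $w$ is a continuous monoidal natural isomorphism.

An \emph{anomalous action} of a Lie group $K$ on $M$ is a homomorphism $K\to\Out(M)$ with a Borel lift $\alpha$. Thus a kernel is an injective anomalous action. We take $\alpha_e=\id$ and choose a normalized Borel map $u:K^2\to\U(M)$ with $\alpha_g\alpha_h=\Ad u(g,h)\circ\alpha_{gh}$. The \emph{obstruction} is the class in Borel group cohomology of the scalar cocycle
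\[
\alpha_g(u(h,l))\,u(g,hl)\,u(gh,l)^*\,u(g,h)^* .
\]
Rescaling $u$, we can make this any prescribed normalized representative of its class. Two anomalous actions are \emph{conjugate} if they are conjugate by an element of $\Out(M)$.

Fix a smooth function $\phi$ on $[0,\pi]$, flat at both ends, with $\phi(0)=0$ and $\phi(\pi)=1$. Let $\sigma:G\to P$ be a Borel section with $\sigma(\exp X)=\exp(\phi X)$ for small $X$. Let $\ell(g,h)\in H$ be normalized Borel lifts of $\sigma(g)\sigma(h)\sigma(gh)^{-1}$ that are smooth near $(e,e)$. The equation
\begin{equation}\label{omega}
{}^{\sigma(g)}\ell(h,l)\;\ell(g,hl)=\omega(g,h,l)\,\ell(g,h)\,\ell(gh,l)
\end{equation}
defines a normalized cocycle $\omega$ that is smooth near the identity. If $\RR$ has level $k$, then $\pi_0\RR$ is lifted by $(R_0\circ\sigma,R_1\circ\ell)$ and has obstruction $k[\omega]$. We will use two known facts.

\begin{itemize}
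\item[(F1)] For compact $K$ we have $\mathrm H^3(K,\U(1))\cong \mathrm H^4(BK,\Z)$, and $[\omega]$ generates $\mathrm H^3(G,\U(1))\cong\Z$; see \cite[\S V]{WW} or \cite[Theorem~1.1]{BK}. For $Z\subseteq G$ central, the pullback $\mathrm H^3(G/Z,\U(1))\to\mathrm H^3(G,\U(1))$ is injective, and $k[\omega]$ lies in its image if and only if $Z$ is $k$-admissible \cite[Theorem~6]{Hen}.
\item[(F2)] For compact $K$, every class in $\mathrm H^3(K,\U(1))$ is the obstruction of a $K$-kernel on the hyperfinite II$_1$ factor (Wassermann, see \cite[\S2.1]{Nis}). Tensoring with $A$, the same is true on $A$.
\end{itemize}

The next two lemmas reduce the study of representations to that of anomalous actions.

\begin{lemma}\label{equiv}
Two representations of the same level on $M$ are equivalent if and only if their anomalous actions are conjugate.
\end{lemma}

\begin{proof}
One direction is clear. For the other we may assume $\pi_0\RR=\pi_0\RR'$. Then
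\[
E=\{(w,\gamma)\in\U(M)\rtimes_{R_0}P\mid R_0'(\gamma)=\Ad w\circ R_0(\gamma)\}
\]
is a Polish central extension of $P$ by $\U(1)$. Since the levels agree, $j(\partial\Phi)=(R_1'(\Phi)R_1(\Phi)^*,\partial\Phi)$ is a well-defined continuous homomorphism $\Omega\to E$. Its image is closed, and it is normal by the equivariance of $R_1$ and $R_1'$. The quotient $E/j(\Omega)$ is a compact central extension of $G$ by $\U(1)$, so it splits. The preimage in $E$ of a splitting is a closed subgroup that projects bijectively to $P$. By the open mapping theorem it is the graph of a continuous map $w$, which has the required properties.
\end{proof}

\begin{lemma}\label{strictify}
Every anomalous action of $G$ on $A$ with obstruction $k[\omega]$ is conjugate to $\pi_0\RR$ for a representation $\RR$ of level $k$.
\end{lemma}

\begin{proof}
This is a variant of the stabilization trick of \cite{Sut}. Let $(\beta,v)$ be a lift with cocycle $\omega^k$. Let $(\varpi,\mathcal H)$ be a continuous unitary representation of $H$ with $\varpi(z)=z^k$, for instance a tensor power of the basic representation or of its conjugate. For $\gamma\in P$ with end point $g$, write $\gamma=\partial(\Phi_\gamma)\sigma(g)$ with $\Phi_\gamma$ Borel in $\gamma$. For $y\in G$, put
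\[
b(\gamma,y)={}^{\sigma(gy)^{-1}}(\Phi_\gamma\,\ell(g,y)),
\]
which is a lift of $\sigma(gy)^{-1}\gamma\,\sigma(y)$. If $\eta$ has end point $h$, the Peiffer identity and \eqref{omega} give
\[
b(\gamma,hy)\,b(\eta,y)=\omega(g,h,y)\,z(\gamma,\eta)\,b(\gamma\eta,y),\qquad z(\gamma,\eta)=\Phi_\gamma\,{}^{\sigma(g)}\Phi_\eta\,\ell(g,h)\,\Phi_{\gamma\eta}^{-1}\in\U(1).
\]
Define unitaries in $A\bar\otimes\mathcal B(L^2(G,\mathcal H))$ by
\[
(w_\gamma\xi)(gy)=\big(v(g,y)^*\otimes\varpi(b(\gamma,y))\big)\xi(y),\qquad (R_1(\Phi)\xi)(y)=\big(1\otimes\varpi({}^{\sigma(y)^{-1}}\Phi)\big)\xi(y),
\]
and put $R_0(\gamma)=\Ad w_\gamma\circ(\beta_g\otimes\id)$. In the product $w_\gamma(\beta_g\otimes\id)(w_\eta)v(g,h)w_{\gamma\eta}^*$ the two factors $\omega(g,h,y)^{\pm k}$ cancel, leaving the scalar $z(\gamma,\eta)^k$. So $R_0$ is a homomorphism. The two compatibilities with $R_1$ follow from the formula for $\partial b$. Both maps are Borel homomorphisms of Polish groups, hence continuous. Finally, $\beta\otimes\id$ is conjugate to $\beta$ under the isomorphism $A\bar\otimes\mathcal B(\ell^2)\cong A$ given by a row of isometries.
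\end{proof}

Near the identity, conjugation in $G$ can be lifted to the string 2-group. The lift is not trivial on the diagonal, and this is where the level will enter.

\begin{lemma}\label{cocycle}
Let $B\subseteq G$ be a small conjugation invariant open ball around $e$, and write ${}^\eta g=\eta(\pi)g\eta(\pi)^{-1}$. There is a smooth map $c:P\times B\to H$ with $c(\eta,e)=1$ and $\partial c(\eta,g)=\eta\,\sigma(g)\,\eta^{-1}\sigma({}^\eta g)^{-1}$ such that
\begin{equation}\label{ccocycle}
c(\eta\eta',g)={}^\eta c(\eta',g)\;c(\eta,{}^{\eta'}g),\qquad c(\partial\Phi,g)=\Phi\;{}^{\sigma(g)}\Phi^{-1}.
\end{equation}
For $g=\exp X$, the element $c(\sigma(g),g)\in\U(1)$ equals $\exp\big(\tfrac{i\nu}2|X|^2+O(|X|^3)\big)$.
\end{lemma}

\begin{proof}
Let $\widehat P$ consist of the pairs $(\eta,c)$, where $c:B\to H$ is a smooth lift of $g\mapsto\eta\sigma(g)\eta^{-1}\sigma({}^\eta g)^{-1}$ with $c(e)=1$. The first formula in \eqref{ccocycle} makes $\widehat P$ an extension of $P$ by $\{f\in C^\infty(B,\U(1))\mid f(e)=1\}$, which is a Fr\'echet space via the logarithm. The second formula embeds $\Omega$ in $\widehat P$, and the image is normal by the Peiffer identity. The quotient is an extension of $G$ by a Fr\'echet space, with smooth local sections. A partition of unity gives a global smooth section, and averaging its cocycle over $G$ gives a smooth splitting. The preimage of this splitting in $\widehat P$ is the graph of the required map $c$.

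Differentiating $c$ at $g=e$ gives a representation of $P$ on $\mathfrak h\oplus\g$. We identify this space with $P\g\oplus\R$ by $((Z,a),X)\mapsto(Z+\phi X,a)$. The derived representation has the form $Y\cdot(Z,a)=([Y,Z],b(Y,Z))$. We have $b=b_0$ if $Z$ is a loop, by \eqref{lieaction}. We also have $b=b_0$ if $Y$ is a loop, by the second formula in \eqref{ccocycle} and integration by parts. Formula \eqref{lieaction} defines a representation on $P\g\oplus\R$ as well. Hence $b-b_0$ descends to a 1-cocycle $\g\to\g^*$, and by Whitehead's lemma it is a linear function of $[Y(\pi),Z(\pi)]$. Thus $b(\phi X,\phi X)=b_0(\phi X,\phi X)=\nu|X|^2/2$. Now $c(\exp(s\phi X),\exp(tX))$ lies in $\U(1)$, equals $1$ for $st=0$, and has mixed derivative $ib(\phi X,\phi X)$ at the origin. This gives the last claim.
\end{proof}

\section{Local intertwiners}\label{sec:local}

In this section and the next, $\RR$ is a representation of level $k\neq0$ on an arbitrary type III$_1$ factor $M$. Let $N$ be the core of $M$. It is a II$_\infty$ factor with a trace $\tau$ and a flow $\theta$ such that $\tau\theta_s=e^{-s}\tau$ and $N^\theta=M$. The canonical extension of automorphisms turns $\RR$ into a representation on $N$ that preserves $\tau$ and commutes with $\theta$. We put
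\[
\Gamma=G\times\R,\qquad\alpha_{(g,s)}=R_0(\sigma(g))\circ\theta_s,\qquad\chi(g,s)=e^{-s},\qquad u=R_1\circ\ell .
\]
Functions on $G$ are regarded as functions on $\Gamma$. Choose a bi-invariant product metric on $\Gamma$. Let $|g|$ be the distance to $e$, and let $B_r$ be the closed ball of radius $r$. We scale the metric so that $B_{1000}$ lies in an exponential chart on which all the local data of Section~\ref{sec:reps} are smooth.

For $a\in N$ and $g\in\Gamma$, we consider the \emph{symbol} $a\delta_g$ of degree $g$, and we identify $a$ with $a\delta_e$. We define a product, an involution and conjugations $\Cj_h$ by
\begin{gather*}
a\delta_g*b\delta_h=a\alpha_g(b)u(g,h)\delta_{gh},\qquad (a\delta_g)^\sharp=\alpha_g^{-1}(a^*)u(g^{-1},g)^*\delta_{g^{-1}},\\
\delta_h*z=\Cj_h(z)*\delta_h .
\end{gather*}
If $z_i$ has degree $g_i$, then $z_1*(z_2*z_3)=\omega(g_1,g_2,g_3)^k(z_1*z_2)*z_3$. An \emph{associator factor} is a finite product of values of $\omega^{\pm1}$ at words in the group variables involved. It is smooth and depends only on the $G$-components. Since $\omega$ is normalized, it differs from $1$ by terms of at least third order at the identity. We write $\simeq$ for equality up to an associator factor. Rebracketing, together with $\delta_g^\sharp*\delta_g=1$, gives
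\begin{equation}\label{rel1}
\Cj_h(z)\simeq(\delta_h*z)*\delta_h^\sharp,\qquad \Cj_h(z*w)\simeq\Cj_h(z)*\Cj_h(w),\qquad \Cj_h(z^\sharp)\simeq\Cj_h(z)^\sharp,
\end{equation}
as well as $z^{\sharp\sharp}\simeq z$ and $(z*w)^\sharp\simeq w^\sharp*z^\sharp$.

Let $\mathcal X=L^2(\Gamma,L^2(N,\tau))$, and think of $\xi\in\mathcal X$ as $\int\xi(h)\delta_h\,dh$. Symbols act by left and right multiplication:
\[
(\lambda(a\delta_g)\xi)(gh)=a\alpha_g(\xi(h))u(g,h),\qquad(\rho(a\delta_g)\xi)(hg)=\xi(h)\alpha_h(a)u(h,g).
\]
In particular, $\mathcal X$ is an $N$-$N$-bimodule. Let $\mathcal B$ be the commutant of the right action, and let $\mathcal E\subseteq\mathcal B$ be the commutant of both actions. Then $\mathcal B$ is the weak$^*$ closed span of the operators $\lambda(z)f$, with $z$ a symbol and $f\in L^\infty(\Gamma)$. Since $N$ is a factor, $L^\infty(\Gamma)$ is maximal abelian in $\mathcal E$. We write $p_r\in L^\infty(\Gamma)$ for the indicator function of $B_r$.

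A smooth function on a neighborhood of a product of closed balls, with values in a Banach space, is a sum of elementary tensors that converges absolutely in every $C^m$ norm; one may take a Fourier series. We will use such expansions repeatedly. For instance, a smooth function $F(h',h)=\sum_jf_j'(h')f_j(h)$ acts on operators supported over a ball by the \emph{Schur product} $F\circ T=\sum_jf'_jTf_j$. For operators, $\simeq$ means equality up to the Schur product with an associator factor. The formulas for $\lambda$ and $\rho$ give, for symbols $z$ and $w$,
\begin{equation}\label{rel2}
\lambda(z)\lambda(w)\simeq\lambda(z*w),\qquad\lambda(z)^*\simeq\chi(h'h^{-1})^{-1}\circ\lambda(z^\sharp),\qquad\rho(z)^*\simeq\rho(z^\sharp).
\end{equation}
The factor $\chi$ appears because $\tau\alpha_g=\chi(g)\tau$.

For $r\leq10$, let $\W(r)$ be the weak$^*$ closed span of the operators $\lambda(z)p_{10}$, where $z$ is a symbol with degree in $B_r$. We write $z$ for an element of $\W(r)$, and $\lambda(z)$ when we regard it as an operator. Identities between normal maps on $\W(r)$ can be checked on symbols.

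\begin{lemma}\label{calculus}
\begin{enumerate}
\item[(a)] For smooth $f$, the formula $m_f(a\delta_g)=f(g)a\delta_g$ defines a normal operator on $\W(r)$. Its norm is bounded, uniformly in $r$, by a constant times a fixed $C^m$ norm of $X\mapsto f(\exp rX)$ on $\{|X|\leq2\}$.
\item[(b)] There is a normal $N$-bimodular map $\Lambda:p_5\mathcal Bp_5\to\W(10)$ with $\Lambda(\lambda(z)f)=(\int f)\,z$ whenever $z$ is a symbol and $\lambda(z)f\in p_5\mathcal Bp_5$. If $\Lambda(Tf)=0$ for all continuous $f$, then $T=0$.
\item[(c)] The operations $*$ and $\sharp$ extend to bounded, separately normal operations on $\W(2)$. The maps $z\mapsto\rho(z)p_1$ and $\Cj_h$, $h\in B_1$, extend to uniformly bounded normal maps on $\W(1)$.
\item[(d)] For $z,w$ in the unit ball of $\W(r)$, we have, up to errors of norm $O(r)$ uniformly in $h\in B_1$,
\begin{gather*}
\lambda(z)\lambda(w)p_2=\lambda(z*w)p_2,\qquad\lambda(z)^*p_2=\lambda(z^\sharp)p_2,\\
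\Cj_h(z*w)=\Cj_h(z)*\Cj_h(w),\qquad\Cj_h(z^\sharp)=\Cj_h(z)^\sharp .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $m_f$ is the Schur product with $f(h'h^{-1})$, which we may cut off smoothly to $|h'h^{-1}|\leq2r$. Partition $B_{10}$ into sets of diameter at most $r$ whose $3r$-neighborhoods have bounded overlap. This splits the multiplier into a bounded number of families of mutually orthogonal blocks. After rescaling by $r$, the function on each block has derivatives controlled by the stated norm, and we expand it.

(b) For $l\in B_{15}$, conjugation by the unitary $\rho(\delta_l)$, followed by the Schur product with an associator factor, is an injective normal map $T\mapsto T_l$ with $(\lambda(z)f)_l=\lambda(z)f(\,\cdot\,l^{-1})$. These maps are uniformly bounded and Borel in $l$. Put $\Lambda(T)=\int_{B_{15}}T_l\,p_{10}\,dl$. Suppose that $\Lambda(Tf)f'=0$ for all continuous $f,f'$. The functions $f(hl^{-1})f'(h)$ span a dense subspace of $C(B_{10}\times B_{15})$. So $T_lp_{10}=0$ for almost all $l$, and $T=0$.

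(c) By (b), $z\in\W(4)$ is a fixed multiple of $\Lambda(\lambda(z)p_1)$. It therefore suffices to express the operations after multiplication by $p_1$. Expanding $\omega^{-k}=\sum_jf_j\otimes f_j'\otimes f_j''$, we have
\[
\lambda(z*w)p_1=\sum\nolimits_j\lambda(m_{f_j}z)\lambda(m_{f_j'}w)f_j''p_1 .
\]
For $\sharp$ use \eqref{rel2}, and for $\Cj_h$ use \eqref{rel1}. For $\rho$ use $\rho(z)\simeq\mathcal J\lambda(z^\sharp)\mathcal J$, where $\mathcal J\xi=\xi^\sharp$ is bounded over every ball.

(d) On symbols, each identity holds up to a smooth factor. This factor equals $1$ when the degrees of $z$ and $w$ are $e$. So it is $1$ plus a finite sum of terms, each of which is a smooth function times an exponential coordinate of one of the degrees. By (a), such a coordinate acts on $\W(r)$ with norm $O(r)$.
\end{proof}

The \emph{support} of $z$ is the smallest closed set $S$ such that $m_fz=0$ for all $f$ vanishing near $S$. Then $z$ lies in the weak$^*$ closed span of the symbols with degree in any given neighborhood of $S$. Consequently, supports behave under $*$, $\sharp$ and $\Cj_h$ as degrees do.

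\begin{definition}
For $r\leq1$, the space of \emph{local intertwiners} is
\[
Q(r)=\{x\in\W(r)\mid a*x=x*a\text{ for all }a\in N\}.
\]
\end{definition}

Multiplication by elements of $N$ is strictly associative, so $m_f$, $*$, $\sharp$ and $\Cj_h$ preserve the property of commuting with $N$.

\begin{lemma}\label{localE}
An element of $Q(r)$ with support in $\{e\}$ is a scalar. If $Q(r)=\C$, then $p_{r/2}\mathcal Ep_{r/2}=L^\infty(B_{r/2})$.
\end{lemma}

\begin{proof}
Let $S,S'$ denote disjoint compact sets. If $\supp x\subseteq\{e\}$, then $1_{S'}\lambda(x)1_S=0$ for all such sets. So $\lambda(x)p_1\in\mathcal E$ commutes with $L^\infty(\Gamma)$, and is a function. Applying $\Lambda$ shows that $x$ is a scalar.

Let $T\in p_{r/2}\mathcal Ep_{r/2}$. Then $\Lambda(1_{S'}T1_Sf)$ lies in $Q(r)$ and has support in $S'S^{-1}\not\ni e$. If $Q(r)=\C$, it vanishes for all $f$. Hence $1_{S'}T1_S=0$, and again $T$ is a function.
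\end{proof}

The maps $\Cj_h$ do not form an action. We correct them with Lemma~\ref{cocycle}. For $\eta\in P$, put
\[
\kappa_\eta(a\delta_g)=R_0(\eta)(a)\,R_1(c(\eta,g))\,\delta_{{}^\eta g}.
\]
By \eqref{ccocycle}, this is an action of $P$ on symbols in which $\partial\Phi$ acts by conjugation with $R_1(\Phi)\in N$. For $l\in G$ with $|l|\leq1$, comparison with $\Cj_l(a\delta_g)=\alpha_l(a)u(l,g)u(lgl^{-1},l)^*\delta_{lgl^{-1}}$ gives
\begin{equation}\label{S}
\Cj_l=m_{S(l,\cdot)}\circ\kappa_{\sigma(l)},\qquad S(e,g)=1,\qquad S(g,g)=c(\sigma(g),g)^{-k},
\end{equation}
for a smooth $\U(1)$-valued function $S$ with $S(l,e)=1$. Every $\eta\in P$ is the product of a loop and a bounded number of such paths $\sigma(l)$. So $\kappa$ extends to a uniformly bounded action by normal maps on $\W(1)$. On $Q(r)$ the loops act trivially, and we obtain an action $\kappa$ of $G$. It is Borel and the predual is separable, so it is weak$^*$ continuous. By Lemma~\ref{calculus}(d), it preserves $*$ and $\sharp$ up to $O(r)$, uniformly on $G$.

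\section{Strict outerness}\label{sec:outer}

We show that $Q(r)=\C$ for small $r$. We first treat the invariant elements, then each isotypic component, and finally all components at once.

\begin{lemma}\label{invariant}
For small $r$, every $\kappa$-invariant element of $Q(r)$ is a scalar.
\end{lemma}

\begin{proof}
Let $r\leq1/4$ and let $x\in Q(r)$ be invariant. The formula $\theta_t(a\delta_g)=\theta_t(a)\delta_g$ defines a unitarily implemented flow on $\W(r)$ that commutes with $\kappa$ and with all $m_f$. By weak$^*$ density we may assume that $x$ has compact spectrum for this flow. On the norm closed span $\mathcal Y$ of the elements $m_f\theta_t(x)$, we then have $\theta_t=e^{tD}$ for a bounded operator $D$ with imaginary spectrum. By \eqref{S},
\begin{equation}\label{Cx}
\Cj_{(l,t)}(x)=m_{S(l,\cdot)}\,e^{tD}x .
\end{equation}
So $h\mapsto\Cj_h(x)$ is smooth in norm. By \eqref{rel1}, so is $h\mapsto\Cj_h(x^\sharp)$.

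We compute $\rho(x)$ in two ways, compressing all operators by $p_{1/2}$. For a smooth $\W(r)$-valued function $F(h',h)=\sum_jf_j'(h')f_j(h)z_j$, put $\lambda[F]=\sum_jf_j'\lambda(z_j)f_j$. This is independent of the expansion, because spaces of smooth functions are nuclear. We claim that
\begin{equation}\label{rholambda}
\rho(y)=\lambda[\Cj_h(y)]\qquad\text{for }y=x\text{ and }y=x^\sharp .
\end{equation}
Let $\xi,\eta$ be bounded Borel functions on $B_{1/2}$ with values in a finite-dimensional subspace of $N\cap L^2(N)$. We regard them both as vectors and as elements of $\W(1)$. Expand $\Cj_h(y)=\sum_jf_j(h)z_j$. Since $\Cj_h(y)$ commutes with $N$,
\[
\xi*y=\int\Cj_h(y)*\xi(h)\delta_h\,dh=\sum\nolimits_jz_j*(f_j\xi).
\]
For all $z\in\W(1)$ we have $\lambda(\xi*z)\eta=\rho(\eta)\rho(z)\xi$ and $\lambda(z*\xi)\eta=\rho(\eta)\lambda(z)\xi$, where $\rho(\eta)=\int\rho(\eta(h)\delta_h)\,dh$. Indeed, both formulas are tautological for symbols. The operators $\rho(\eta)$ have no common kernel, so $\rho(y)\xi=\sum_j\lambda(z_j)f_j\xi$. This proves \eqref{rholambda}.

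Now take the adjoint of \eqref{rholambda} for $y=x^\sharp$. This exchanges $h$ and $h'$. Using \eqref{rel1} and \eqref{rel2}, and comparing with \eqref{rholambda} for $y=x$, we find an associator factor $\Theta$ such that $\lambda[F]=0$ for
\[
F(h',h)=\Cj_h(x)-\chi(h'h^{-1})^{-1}\,\Theta(h',h)\,\Cj_{h'}(x).
\]
If $\psi$ is a probability density supported near $e$, then $\Lambda(f'\lambda(z)f\psi)=m_{f''}z$ with $f''(g)=\int f'(gh)f(h)\psi(h)\,dh$. As $\psi$ concentrates at $e$, this converges to $f(e)m_{f'}z$. Hence $F(\,\cdot\,,e)$ is annihilated by the map $f'\otimes z\mapsto m_{f'}z$. Writing $s$ for the $\R$-coordinate on $\Gamma$ and inserting \eqref{Cx}, we obtain
\begin{equation}\label{twist}
x=m_q\exp\big(m_s(1+D)\big)\,x,\qquad q(g)=\Theta(g,e)\,S(g,g).
\end{equation}
By \eqref{S} and Lemma~\ref{cocycle},
\[
q(\exp X)=\exp\big(-\tfrac{ik\nu}2|X|^2+O(|X|^3)\big).
\]
The function $q$ does not depend on $x$. Since $k\neq0$, we can choose $r$ so that $q(g)\neq1$ for all $g\in G$ with $0<|g|\leq r$.

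The operators $m_f$ and $D$ generate a commutative Banach algebra on $\mathcal Y$, in which $m_q\exp(m_s(1+D))=1$ by \eqref{twist}. A character of this algebra evaluates $f$ at a point $(g,s)\in B_r$ and sends $D$ to $ip$ with $p\in\R$. Then $q(g)e^{s(1+ip)}=1$. Taking absolute values gives $s=0$, and then $g=e$. If $f$ vanishes near the identity of $\Gamma$, choose $f'$ vanishing at the identity with $ff'=f$. Then $m_{f'}$ is quasinilpotent and $m_f(1-m_{f'})=0$, so $m_f=0$ on $\mathcal Y$. Thus $x$ is supported at the identity, and Lemma~\ref{localE} applies.
\end{proof}

As $r$ tends to zero, the spaces $Q(r)$ approach a C$^*$-algebra. Fix a free ultrafilter $\uu$ on $\mathbb N$, and consider the bounded sequences $(x_n)$ in $Q(1)$ whose supports shrink to $e$. The operators $\lambda(x_n)$ act on the closure of $\bigcup_{t<2}p_t\mathcal X^\uu$ in the ultrapower of $\mathcal X$. By Lemma~\ref{calculus}(d), this action takes $*$ to the product and $\sharp$ to the adjoint. Let $\mathfrak Q$ be the norm closure of the resulting $*$-algebra. By Lemma~\ref{calculus}(b), the norm of $(x_n)$ in $\mathfrak Q$ is equivalent to $\lim_\uu\|x_n\|$. Every sequence $(l_n)$ in $G$ defines a $*$-automorphism $(x_n)\mapsto(\kappa_{l_n}x_n)$ of $\mathfrak Q$. In particular $G$ acts on $\mathfrak Q$, though perhaps not continuously.

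\begin{lemma}\label{isotypic}
For each non-trivial irreducible representation $\pi$ of $G$, there is $r>0$ such that the $\pi$-isotypic component $Q_\pi(r)$ vanishes.
\end{lemma}

\begin{proof}
The spaces $Q_\pi(r)$ decrease with $r$ and have zero intersection, by Lemma~\ref{localE}. If none of them vanishes, they are all infinite-dimensional. The bounded sequences $x_n\in Q_\pi(1/n)$ then give an infinite-dimensional subspace of $\mathfrak Q$ of type $\pi$.

Let $\mathfrak Q_c\subseteq\mathfrak Q$ be the closure of the set of sequences for which the maps $l\mapsto\kappa_lx_n$ are equicontinuous up to an error tending uniformly to zero. This is a unital C$^*$-algebra containing the above subspace. The group $G$ acts continuously on it, and averages over $G$ can be computed termwise. By Lemma~\ref{invariant}, the action is ergodic. But an ergodic action of a compact group on a unital C$^*$-algebra has finite-dimensional isotypic components \cite[Proposition~2.1]{HLS}.
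\end{proof}

\begin{proposition}\label{Qtrivial}
We have $Q(r)=\C$ for small $r$.
\end{proposition}

\begin{proof}
Suppose that $Q(r)\neq\C$ for all $r$.

\emph{The scale.} Let $\varepsilon(r)$ be the supremum of all $\varepsilon\leq1$ for which there is $x\in Q(r)$ with
\begin{equation}\label{almost}
\dist(x,\C)=1,\qquad\|\kappa_lx-x\|\leq\tfrac12\quad\text{for all }l\in G\text{ with }|l|\leq\varepsilon .
\end{equation}
Subtracting a scalar, we may always take $\|x\|\leq2$. The $G$-finite elements are weak$^*$ dense in $Q(r)$, so $\varepsilon(r)>0$.

We claim that $\varepsilon(r)\to0$ as $r\to0$. Otherwise \eqref{almost} can be solved for all $r$ with a fixed $\varepsilon$. Let $f$ be a $G$-finite function on $G$ that is sufficiently close in $L^1$ to a probability density supported in $\{|l|\leq\varepsilon\}$. Then $\int f(l)\kappa_lx\,dl$ has distance less than $1$ from $x$, so it is not a scalar. It lies in a finite sum of isotypic components whose types do not depend on $r$. This contradicts Lemmas~\ref{invariant} and~\ref{isotypic}.

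Let $r_n\to0$ and $\varepsilon_n=\varepsilon(r_n)/2$. By the definition of $\varepsilon(r_n)$, for large $n$ we have
\begin{equation}\label{poincare}
\dist(y,\C)\leq2\sup_{|l|\leq3\varepsilon_n}\|\kappa_ly-y\|\qquad\text{for all }y\in Q(r_n).
\end{equation}
On the other hand, take a solution of \eqref{almost} for $r_n$ and $\varepsilon_n$, and average it over $\{|l|\leq\varepsilon_n\}$. This gives a bounded sequence $x_n\in Q(r_n)$ with $\dist(x_n,\C)\geq\frac12$ and $\|\kappa_lx_n-x_n\|\leq L|l|/\varepsilon_n$, for a constant $L$.

\emph{The rescaled algebra.} Call a sequence $(y_n)$ in $\mathfrak Q$ \emph{regular} if $\|\kappa_ly_n-y_n\|\leq L|l|/\varepsilon_n+o(1)$ for some $L$, uniformly in $l$. The closure $\mathfrak L$ of the set of regular sequences is a $G$-invariant C$^*$-subalgebra. Since $\varepsilon_n\to0$, the formula
\[
\gamma_X(y_n)=(\kappa_{\exp(\varepsilon_nX)}\,y_n)
\]
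defines a norm continuous action of the \emph{abelian} group $\g$ on $\mathfrak L$. It satisfies $\kappa_l\gamma_X\kappa_l^{-1}=\gamma_{\Ad_lX}$. We write $\mathrm{Sp}(y)\subseteq\g^*$ for the Arveson spectrum of $y$.

For a compact subset $S$ of the Lie algebra of $\Gamma$, let $\mathfrak L(S)$ be the closure of the set of regular sequences such that $r_n^{-1}\log(\supp y_n)$ lies eventually in every neighborhood of $S$. These subspaces are $\gamma$-invariant, and
\[
\mathfrak L(S)\mathfrak L(S')\subseteq\mathfrak L(S+S'),\qquad\mathfrak L(S)^*=\mathfrak L(-S),\qquad\kappa_l\mathfrak L(S)=\mathfrak L(\Ad_lS).
\]
Let $S_0$ be the ball of radius $\frac12$. Passing to the limit in \eqref{poincare} gives $\dist(y,\C)\leq L'\sup_{|X|\leq3}\|\gamma_Xy-y\|$ on $\mathfrak L(S_0)$, for a constant $L'$. If $\mathrm{Sp}(y)$ lies in the ball of radius $\delta$, Bernstein's inequality bounds this supremum by $3\delta\dist(y,\C)$. So there is $\delta>0$ such that
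\begin{equation}\label{gap}
y\in\mathfrak L(S_0),\quad\mathrm{Sp}(y)\subseteq\{|p|\leq\delta\}\qquad\Longrightarrow\qquad y\in\C .
\end{equation}

\emph{The contradiction.} By \eqref{poincare}, the element $x=(x_n)\in\mathfrak L$ is not $\gamma$-invariant. We decompose it by a finite partition of unity, using multipliers of the form $f(r_n^{-1}\log(\cdot))$. By Lemma~\ref{calculus}(a), these multipliers are uniformly bounded and have commutators of norm $O(|l|)$ with $\kappa_l$. So they preserve regular sequences. We obtain a set $S$ of diameter at most $\frac14$ and an element of $\mathfrak L(S)$ whose spectrum contains a point $p\neq0$.

Since $\g$ has trivial center, there is $l\in G$ close to $e$ such that $p'=\Ad^*_lp$ satisfies $0<|p'-p|\leq\delta/2$ and such that $\Ad_lS-S\subseteq S_0$. Choose a non-zero $y\in\mathfrak L(S)$ whose spectrum lies within $|p'-p|/3$ of $p$. By \eqref{gap}, both $yy^*$ and $y^*\kappa_l(y)$ are scalars. The spectrum of the second does not contain $0$, so it vanishes. Hence $\|y\|^2\kappa_l(y)=yy^*\kappa_l(y)=0$, which is absurd.
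\end{proof}

We call a kernel $\alpha$ of a Lie group $\overline\Gamma$ on $N$ \emph{strictly outer} if the endomorphism algebra of the bimodule $\int^\oplus L^2(N)_{\alpha_g}\,dg$ is $L^\infty(\overline\Gamma)$. This does not depend on the lift. For a genuine action it is the usual condition $N'\cap(N\rtimes\overline\Gamma)=\C$.

\begin{theorem}\label{strict}
Let $\RR$ be a representation of non-zero level on a type III$_1$ factor $M$. Then $Z=Z_\RR$ is central, and $\alpha$ induces a strictly outer kernel of $\overline\Gamma=G/Z\times\R$ on the core $N$.
\end{theorem}

\begin{proof}
Choose $r$ with $Q(r)=\C$. If $g\in B_r$ and $\alpha_g=\Ad v$, then $v^*\delta_g\in Q(r)$, so $g=e$. Hence the kernel $Z'$ of $\Gamma\to\Out(N)$ is discrete and normal, and therefore central. It lies in $G$, because inner automorphisms preserve $\tau$. Thus it is finite, and it contains $Z$.

Let $z\in Z'$ and $\alpha_z=\Ad v$. Since $\alpha_z$ commutes with $\theta$, the unitary $v$ is an eigenvector of $\theta$. So $\alpha_z|_M$ is a modular automorphism $\sigma_t^\varphi$ up to an inner automorphism. As $z$ has finite order and $M$ has type III$_1$, we get $t=0$. Hence $Z'=Z$.

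Let $\overline{\mathcal E}$ be the endomorphism algebra for $\overline\Gamma$. It contains $L^\infty(\overline\Gamma)$ as a maximal abelian subalgebra. Conjugation by $\lambda(\delta_g)$ and $\rho(\delta_g)$ preserves $\overline{\mathcal E}$ and acts on $L^\infty(\overline\Gamma)$ by left and right translations. So the center of $\overline{\mathcal E}$ is $L^\infty(\overline\Gamma/\Gamma_0)$ for a closed normal subgroup $\Gamma_0$. By Lemma~\ref{localE}, the indicator function of a small ball $B$ is an abelian projection in $\overline{\mathcal E}$, and so are its translates. The center therefore restricts onto $L^\infty(B)$, which means that $\Gamma_0$ is discrete.

For $z\in\Gamma_0$, the abelian projections $1_B$ and $1_{zB}$ have the same central support, so they are equivalent. A partial isometry between them commutes with $L^\infty(\overline\Gamma/\Gamma_0)$. It thus decomposes into bimodule isomorphisms $L^2(N)_{\alpha_g}\cong L^2(N)_{\alpha_{zg}}$. So $\alpha_z$ is inner and $z=e$. Hence $L^\infty(\overline\Gamma)$ is both central and maximal abelian.
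\end{proof}

\section{The Rohlin property}\label{sec:rohlin}

From now on $M=A$. We put $K=G/Z_\RR$ and $\overline\Gamma=K\times\R$, and we let $(\alpha,u)$ be a lift of the kernel of Theorem~\ref{strict}, obtained from a Borel section $K\to G$. The core $N$ is the hyperfinite II$_\infty$ factor \cite{Con76}.

We fix a faithful normal state $\varphi$ on $A$ and put $\|x\|_\varphi^2=\frac12\varphi(x^*x+xx^*)$. A bounded sequence $(x_n)$ in a factor is \emph{centralizing} if $\|x_n\xi-\xi x_n\|\to0$ for all vectors $\xi$ in the standard form. Such a sequence asymptotically commutes with every element, so inner automorphisms fix it modulo $*$-strongly null sequences. Moreover, $x_n-\varphi(x_n)\to0$ weakly. We write $A_\uu\subseteq A^\uu$ for the asymptotic centralizer and the Ocneanu ultrapower \cite[Chapter~5]{Ocn}.

\begin{definition}\label{defrohlin}
A $K$-kernel on $A$ has the \emph{Rohlin property} if there is a unital $*$-homomorphism $f\mapsto(f_n)$ from $L^\infty(K)$ to the algebra of centralizing sequences modulo $*$-strongly null sequences which is equivariant for left translation and satisfies $\varphi(f_n)\to\int f$.
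\end{definition}

We use ordinary limits in this definition in order to have dominated convergence at our disposal. Ultrapowers enter through the following lemma.

\begin{lemma}\label{lift}
Let $L$ be a von Neumann algebra with a faithful normal state $\psi$. Suppose that for every free ultrafilter $\uu$ we are given a normal state-preserving embedding $\iota^\uu:L\to A^\uu$. Suppose also that each element of a weakly dense $*$-subalgebra has a representing sequence that is independent of $\uu$. Then there are Borel maps $\iota_n:\U(L)\to\U(A)$ such that $(\iota_n(F))_n$ represents $\iota^\uu(F)$ for all $F$ and all $\uu$.
\end{lemma}

\begin{proof}
Exponentiating self-adjoint elements of the subalgebra, we find a dense sequence $F^j$ in $\U(L)$ with unitary representing sequences $(F^j_n)$ independent of $\uu$. Then $\|F^i_n-F^j_n\|_\varphi\to\|F^i-F^j\|_\psi$ as $n\to\infty$. Let $m(n)\to\infty$ so slowly that the error is at most $1/m(n)$ for $i,j\leq m(n)$. Put $\iota_n(F)=F^j_n$, where $j$ is the first index such that $F^j$ is nearest to $F$ among $F^1,\dots,F^{m(n)}$. Then $\limsup_n\|\iota_n(F)-F_n^i\|_\varphi\leq\|F-F^i\|_\psi$ for all $i$, which proves the claim.
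\end{proof}

A \emph{covariant bimodule} is an $N$-$N$-bimodule with a Borel family of unitaries $U_g$, $g\in\overline\Gamma$, such that $U_g(a\xi b)=\alpha_g(a)U_g(\xi)\alpha_g(b)$. An example is $L^2(N)$ with the canonical implementation of $\alpha$. Fix a probability measure $\mu$ on $\overline\Gamma$ equivalent to Haar measure. We write $\mathcal K\prec\mathcal K'$ if there is a net of contractions $W:\mathcal K\to\mathcal K'\otimes\ell^2$ along which
\[
\|W^*W\xi-\xi\|,\qquad\|W(a\xi b)-aW(\xi)b\|,\qquad\int\|WU_g\xi-U_gW\xi\|^2\,d\mu(g)
\]
tend to zero for all $\xi$, $a$ and $b$. This relation is transitive.

\begin{lemma}\label{weak}
For every finite-dimensional unitary representation $V$ of $K$, we have $L^2(N)\otimes V\prec L^2(N)$.
\end{lemma}

\begin{proof}
Put $v(g,h)=\alpha_{gh}^{-1}(u(g,h))$. For a bimodule $\mathcal K$, let $\operatorname{Ind}\mathcal K=L^2(\overline\Gamma,\mathcal K)$, with
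\[
(a\xi b)(h)=\alpha_h^{-1}(a)\xi(h)\alpha_h^{-1}(b),\qquad(U_g\xi)(gh)=v(g,h)\xi(h)v(g,h)^* .
\]
Let $\mathcal S$ be the space of Hilbert--Schmidt operators on $L^2(N)$, with $N$ acting by composition with left multiplications. This is the coarse bimodule. We show that
\[
L^2(N)\otimes V\prec\operatorname{Ind}L^2(N)\prec\operatorname{Ind}\mathcal S\prec L^2(N).
\]

For the first relation, take almost invariant unit vectors $f\in L^2(\overline\Gamma)$, and put $W(\xi\otimes v)(h)=f(h)\,U_h^*\xi\otimes h^{-1}v$. Here the second copy of $V$ is a multiplicity space.

For the second, write $N=N_n\bar\otimes N_n^c$, where $N_n=\mathcal B(\ell^2)\otimes M_{2^n}(\C)$ is an increasing sequence with dense union. Let $\mathcal K_n=L^2(N_n)\otimes L^2(N_n^c)\otimes L^2(N_n^c)$, with $N_n^c$ acting from the left on the second factor and from the right on the third. This bimodule embeds in a multiple of $\mathcal S$. Let $\xi_n\otimes1$ be the projection of $\xi\in L^2(N)$ to $L^2(N_n)\otimes1$. Since $\xi_n\otimes1\to\xi$, the contractions $\xi\mapsto\xi_n\otimes1\otimes1$ are asymptotically isometric and asymptotically bimodular. We apply them pointwise and use dominated convergence.

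The third relation uses strict outerness. By Theorem~\ref{strict}, the operators $\pi(a)=(\alpha_h^{-1}(a))_h$ and the constant right multiplications generate
\[
\mathcal N=L^\infty(\overline\Gamma,\mathcal B(L^2(N))).
\]
Let $\gamma_g\in\Aut(\mathcal N)$ be given by $\gamma_g(T)(gh)=v(g,h)T(h)v(g,h)^*$. Then $\operatorname{Ind}\mathcal S$ is the standard form of $\mathcal N$, with $N$ acting through $\pi$, and $U_g$ is the canonical implementation of $\gamma_g$. Let $\mathcal N_n$ be generated by $\pi(N)$ and the right multiplications by $N_n$. As $N_n$ is a type I factor, $\mathcal N_n\cong N\bar\otimes N_n^{\mathrm{op}}$, and $\gamma_g$ restricts to $\alpha_g\otimes\id$. So the covariant bimodule $L^2(\mathcal N_n)$ is a multiple of $L^2(N)$.

Choose a faithful normal state $\psi$ on $\mathcal N$ with vector $\zeta$ in the positive cone, and identify $L^2(\mathcal N_n)$ with $\overline{\mathcal N_n\zeta}$. The projections $W_n$ onto these subspaces increase to $1$ and commute with the left action. It remains to see that the modular conjugations $J_n$ and the canonical implementations converge. This is a known martingale property \cite{Ara}, and we recall the argument. By \cite{RvD}, $J_nW_n$ is the phase of the difference of the real projections onto $\overline{\mathcal N_n^{\mathrm{sa}}\zeta}$ and $i\,\overline{\mathcal N_n^{\mathrm{sa}}\zeta}$. These differences converge strongly to the corresponding injective operator for $\mathcal N$. So $J_nW_n\to J$ strongly, and $W_n$ is asymptotically right linear.

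The vectors $TJTJ\zeta$ with $T\in\bigcup\mathcal N_n$ are dense in the positive cone of $\mathcal N$. They are limits of the vectors $TJ_nTJ_n\zeta$ in the cones of $\mathcal N_n$. By the Powers--St\o rmer inequality, the cone vector $\zeta_{g,n}$ of $\psi\gamma_g^{-1}|_{\mathcal N_n}$ therefore converges to the cone vector $\zeta_g$ of $\psi\gamma_g^{-1}$. The canonical implementations send $T\zeta$ to $\gamma_g(T)\zeta_{g,n}$ and $\gamma_g(T)\zeta_g$, respectively. So they converge for every $g$.
\end{proof}

For self-adjoint $y,y'$ and a Lipschitz function $f$, the joint spectral theorem for left and right multiplication gives
\begin{equation}\label{lip}
\|f(y)\xi-\xi f(y')\|\leq\operatorname{Lip}(f)\,\|y\xi-\xi y'\| .
\end{equation}

\begin{lemma}\label{central}
Let $V\neq0$ be a finite-dimensional orthogonal representation of $K$. There are linear maps $v\mapsto x_{v,n}$ from $V$ to the self-adjoint part of $A$ such that each sequence $(x_{v,n})_n$ is centralizing, $\alpha_g(x_{v,n})-x_{gv,n}\to0$ strongly for all $g\in K$, and $\liminf_n\|x_{v,n}\|_\varphi>0$ for some $v$.
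\end{lemma}

\begin{proof}
We first work in $N$. Let $W$ run through a net as in Lemma~\ref{weak} for the complexification of $V$. For a finite projection $p$ and $v$ in an orthonormal basis, put $(\eta_j)_j=pW(p\otimes v)p\in L^2(N)\otimes\ell^2$. Both $\sum\eta_j\eta_j^*$ and $\sum\eta_j^*\eta_j$ converge weakly to $p$ in $L^1(N)$. Passing to direct sums $\bigoplus_i\sqrt{t_i}\,W_i$ forms convex combinations of these elements, so by Mazur's theorem we may assume convergence in norm.

We cut $(\eta_j)$ from the left and from the right by the spectral projections of these two operators for $[0,2]$. The change in norm tends to zero. Discarding a small tail, we obtain a finite family $a^v=(a_j^v)$ in $N$ with $\sum a_j^va_j^{v*}\leq2$ and $\sum a_j^{v*}a_j^v\leq2$. For $\xi\in pNp$, both $a^v\xi$ and $\xi a^v$ are asymptotic to $W(\xi\otimes v)$. Letting $p$ increase to $1$ and choosing a diagonal sequence, we achieve this for all $\xi\in L^2(N)$. Along a subsequence, $WU_g-U_gW\to0$ strongly for almost all $g$.

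Extend $a^v$ linearly in $v$, and let $b^v$ be the family of real and imaginary parts of the $a_j^v$. Suppressing the index $n$, the sums $\sum_j(b_j^v)^2$ are bounded, and for all $\xi$ and $v$ we have
\begin{equation}\label{b}
\|b^v\xi\|\to|v|\,\|\xi\|,\qquad\|\alpha_g(b^v)\xi-\xi b^{gv}\|\to0\quad\text{for }g=e\text{ and almost all }g\in\overline\Gamma .
\end{equation}

Put $y_v=\sum_j\epsilon_jb_j^v$, with independent standard real Gaussians $\epsilon_j$. By Wick's formula and the Cauchy--Schwarz inequality, $\|\mathbb E\,y_v^4\|\leq3\|\sum_j(b_j^v)^2\|^2$. For $t>0$, let
\[
x_v=\frac{\dim V}t\int_{|w|=1}\langle v,w\rangle\sin(ty_w)\,dw ,
\]
where $dw$ is the invariant probability measure. These random elements are linear in $v$ and bounded uniformly in $n$. By \eqref{lip} and \eqref{b}, $\mathbb E\|\alpha_g(x_v)\xi-\xi x_{gv}\|^2\to0$ for $g=e$ and almost all $g$. By the bound on fourth moments, $\mathbb E\|(x_v-y_v)\xi\|^2=O(t^2)$ uniformly in $n$.

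Fix unit vectors $v_0$ and $\xi_0$, and take $t$ small. Then $\mathbb E\|x_{v_0}\xi_0\|^2\geq\frac12$ for large $n$. Since $x_{v_0}$ is bounded, the probability that $\|x_{v_0}\xi_0\|\geq\frac12$ is bounded below. By Markov's inequality we can choose samples in this event such that, along a subsequence, $\|\alpha_g(x_v)\xi-\xi x_{gv}\|\to0$ for $g=e$ and almost all $g$, for all $v$ and $\xi$. The resulting sequences are centralizing. The elements $g$ with $\alpha_g(x_{v,n})-x_{gv,n}\to0$ for all $v$ form a conull subgroup, which must be all of $\overline\Gamma$.

In particular $\theta_s(x_{v,n})-x_{v,n}\to0$ for all $s$. By dominated convergence on $L^2(N\rtimes_\theta\R)=L^2(\R,L^2(N))$, the sequences are centralizing in $N\rtimes_\theta\R$. This crossed product is the commutant of the right action of $A=N^\theta$ on $L^2(N)$. Since $A$ has type III, there is an isomorphism $L^2(N)\cong L^2(A)$ of right modules, and it identifies $N\rtimes_\theta\R$ with $A$. For $g\in K$, it takes $U_g$ to the canonical implementation of $\alpha_g|_A$ times a unitary of $A$. So it transports our sequences to sequences in $A$ with the required properties.
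\end{proof}

\begin{proposition}\label{rohlin}
For every representation $\RR$ of non-zero level on $A$, the kernel of $K=G/Z_\RR$ induced by $\pi_0\RR$ has the Rohlin property.
\end{proposition}

\begin{proof}
Let $V_0$ be a faithful orthogonal representation of $K$ without invariant vectors. Equip $E=V_0^{\oplus\dim V_0}$ with the standard Gaussian measure. The group $K$ acts freely on the conull set of bases of $V_0$. A Borel cross-section gives an equivariant embedding $L^\infty(K)\subseteq L^\infty(E)$. It therefore suffices to embed $L^\infty(E)$, which we do by the central limit theorem.

Decompose $E=\bigoplus_iV_i$ into irreducibles, and take sequences $x^i_{v,n}$ for $V_i$ from Lemma~\ref{central}. On centralizing sequences, limits of $\varphi$ are tracial and invariant under automorphisms. After passing to subsequences and rescaling, we thus have $\varphi(x^i_{v,n})\to0$ and $\varphi(x^i_{v,n}x^i_{w,n})\to\langle v,w\rangle$. For $v=(v_i)\in E$, put
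\[
s_{v,m}=m^{-1/2}\sum_i\sum_{j=1}^mx^i_{v_i,n_{ij}},\qquad w_m(v)=\exp(is_{v,m}).
\]
Let the indices $n_{ij}$ tend to infinity one after another. Then summands with different $(i,j)$ become commuting and independent with respect to $\varphi$. By Taylor's formula, $\varphi(w_m(v^1)\cdots w_m(v^r))$ becomes a product over $(i,j)$ of factors $1-\frac1{2m}|v_i^1+\dots+v_i^r|^2+O(m^{-3/2})$. Hence we can choose the indices, depending on $m$, so that as $m\to\infty$ we have
\begin{gather}
\|s_{v,m}\|_\varphi\to|v|,\qquad\|\alpha_g(s_{v,m})\xi-\xi s_{gv,m}\|\to0,\label{clt1}\\
\varphi(w_m(v^1)\cdots w_m(v^r))\to\exp\big(-\tfrac12|v^1+\dots+v^r|^2\big).\label{clt2}
\end{gather}
Here \eqref{clt1} holds for all $v$, for $g=e$ and almost all $g$, and for $\xi$ in a countable dense set containing $\varphi^{1/2}$. The relation \eqref{clt2} holds for $v^1,\dots,v^r$ in a countable dense subgroup of $E$.

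By \eqref{lip} and \eqref{clt1}, the sequences $(w_m(v))_m$ are centralizing, and $\limsup_m\|w_m(v)-w_m(v')\|_\varphi\leq|v-v'|$. So \eqref{clt2} holds for all vectors. Also $\alpha_g(w_m(v))-w_m(gv)\to0$ for all $g$ in a conull subgroup, hence for all $g$. By \eqref{clt2}, the assignment $e^{i\langle v,\cdot\rangle}\mapsto(w_m(v))_m$ preserves $*$-moments. For every $\uu$ it therefore extends to a normal, trace-preserving and equivariant embedding $L^\infty(E)\to A_\uu$. By Lemma~\ref{lift}, every element has a representing sequence independent of $\uu$. A limit relation that holds along every free ultrafilter holds as an ordinary limit, so these sequences satisfy Definition~\ref{defrohlin}.
\end{proof}

\section{The classification}

In the appendix we show that two kernels on $A$ with the Rohlin property and the same obstruction are conjugate (Proposition~\ref{unique}). With this we can prove the results stated in the introduction.

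\begin{proof}[Proof of Theorem~\ref{kernels}]
Write $K=G/Z$ with $G$ simply connected. By (F1), the common obstruction pulls back to $k[\omega]$ with $k\neq0$. By Lemma~\ref{strictify}, both kernels are induced, up to conjugacy, by representations of level $k$ with inner part $Z$. They have the Rohlin property by Proposition~\ref{rohlin}, so they are conjugate by Proposition~\ref{unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\RR$ have level $k\neq0$. By Theorem~\ref{strict}, the group $Z=Z_\RR$ is central. The obstruction of the induced $G/Z$-kernel pulls back to $k[\omega]$. By (F1), $Z$ is $k$-admissible, and this obstruction is determined by $k$ and $Z$. Theorem~\ref{kernels} and Lemma~\ref{equiv} now show that $k$ and $Z$ determine $\RR$ up to equivalence.

Conversely, let $Z$ be $k$-admissible. By (F1) and (F2), there is a $G/Z$-kernel on $A$ whose obstruction pulls back to $k[\omega]$. Lemma~\ref{strictify} gives a representation of level $k$ with inner part $Z$.
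\end{proof}

\begin{proof}[Proof of Corollary~\ref{stringor}]
Let $n=\lfloor d/2\rfloor$. In standard coordinates on a Cartan subalgebra of $\mathfrak{spin}(d)$, the kernel of $X\mapsto\exp(2\pi X)$ is the lattice $D_n$ with its standard inner product. The non-trivial element over $1\in\SO(d)$ comes from $(1,0,\dots,0)$, which has square length $1$. So it lies in no $1$-admissible subgroup. For even $d$ there are two further central elements, lying over $-1\in\SO(d)$. They come from $(\frac12,\dots,\frac12,\pm\frac12)$, of square length $d/8$. They can lie in a $1$-admissible subgroup only if $16$ divides $d$. In that case each has order two, and each of the two vectors spans an even lattice together with $D_n$. So there are three $1$-admissible subgroups if $16$ divides $d$, and one otherwise.

It remains to see that the stringor representation, which has level one, has trivial inner part. In the model of \cite{KLW}, $A$ is generated on Fock space by the Clifford generators supported in $[0,\pi]\subseteq S^1$, and $R_0(\gamma)$ is the Bogoliubov automorphism given by multiplication with $\gamma$. Suppose that $\gamma$ ends over $-1\in\SO(d)$ and that $R_0(\gamma)=\Ad v$ with $v\in\U(A)$. Since $R_0(\gamma)$ commutes with the grading, $v$ is homogeneous. So $v$ commutes or anticommutes with the generators supported in $[\pi,2\pi]$. Thus $v$ implements multiplication by the matrix function $F$ that equals $\gamma$ on $[0,\pi]$ and a constant $\pm1$ on $[\pi,2\pi]$. By the implementability criterion \cite[Theorem~3.3.5]{PR}, this requires $\sum_m|m|\,\|\widehat F(m)\|^2<\infty$. But $F$ is piecewise smooth with a jump at $0$ or at $\pi$, so the sum diverges.
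\end{proof}

\begin{remark}
The theorem also determines tensor products. We have $A\bar\otimes A\cong A$, and a tensor product of automorphisms is inner only if both factors are. So the tensor product of the representations with invariants $(k,Z)$ and $(k',Z')$ has invariants $(k+k',Z\cap Z')$. In particular, every representation of $\String(d)$ on $A$ of level $k>0$ with trivial inner part is equivalent to the $k$-th tensor power of the stringor representation.
\end{remark}

\begin{remark}
The kernels defined by the level $k$ loop group nets have obstruction $k$ times a generator \cite[Theorem~1.1]{BK}. By Theorem~\ref{kernels}, these kernels and their complex conjugates exhaust the $G$-kernels on $A$ with non-zero obstruction, up to conjugacy.
\end{remark}

\appendix

\section{The intertwining argument}

\begin{proposition}\label{unique}
Let $K$ be a compact Lie group. Two $K$-kernels on $A$ with the Rohlin property and the same obstruction are conjugate.
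\end{proposition}

We write $L^0$ for spaces of measurable maps with the topology of convergence in measure. Let
\[
X=L^0(K,\Aut(A))\times L^0(K^2,\U(A)),\qquad\mathcal U=L^0(K,\U(A)).
\]
The Polish group $\mathcal G=\mathcal U\rtimes\Aut(A)$ acts continuously on the Polish space $X$. Automorphisms act by transport of structure, and $w\in\mathcal U$ acts by
\[
w\cdot(\alpha,u)=\big(\Ad w_g\circ\alpha_g,\;w_g\alpha_g(w_h)u(g,h)w_{gh}^*\big).
\]

Let $x=(\alpha,u)$ be a lift of a kernel with the Rohlin property. Then so is every point of $\mathcal Ux$. Put $\widehat A=L^\infty(K,A)$ and $(\widehat\alpha_gF)(y)=\alpha_g(F(g^{-1}y))$. For every $\uu$, the Rohlin sequences and the constant sequences define a normal state-preserving embedding $\widehat A\to A^\uu$ that intertwines $\widehat\alpha_g$ with $\alpha_g$. Let $\iota_n:\U(\widehat A)\to\U(A)$ be given by Lemma~\ref{lift}. These maps have two properties.

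\begin{itemize}
\item[(T1)] The $\varphi$-norm of any $*$-polynomial in constants and in elements $\alpha_g(\iota_n(F))$ converges to the corresponding norm of the same polynomial in the elements $\widehat\alpha_g(F)$.
\item[(T2)] For $\xi\in L^2(A)$, we have $\|\iota_n(F)\xi-\xi\iota_n(F)\|^2\to\int_K\|F(y)\xi-\xi F(y)\|^2\,dy$.
\end{itemize}

Property (T1) holds along every ultrafilter. The formula in (T2) holds for a sequence representing a simple function, because the Rohlin sequences are centralizing. It extends to all $F$ by $*$-strong continuity.

Recall that a sequence of unitaries $v_j$ is centralizing if and only if $\Ad v_j\to\id$. In the next two proofs, $\approx$ means that the difference tends $*$-strongly to zero as $j\to\infty$, almost everywhere in the group variables.

\begin{lemma}\label{dense}
If $x'=(\beta,v)$ is a lift of a kernel with the same scalar cocycle as $x$, then $x'\in\overline{\mathcal Ux}$.
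\end{lemma}

\begin{proof}
Every automorphism of $A$ is approximately inner \cite[Theorem~1]{KST}. So there are $x_j=(\alpha^j,u_j)\in\mathcal Ux$ with $\alpha^j_g\to\beta_g$ for all $g$. The unitaries $d_j(g,h)=u_j(g,h)v(g,h)^*$ then form centralizing sequences. Since the scalar cocycles agree,
\[
\alpha^j_g(d_j(h,l))\,d_j(g,hl)\approx d_j(g,h)\,d_j(gh,l).
\]
Define $F^j_g\in\U(\widehat A)$ by $F^j_g(y)=d_j(g,g^{-1}y)^*$. At $y=ghl$ we get
\[
\big(F^j_g\,\widehat\alpha^j_g(F^j_h)\,u_j(g,h)\,F_{gh}^{j*}\big)(y)=d_j(g,hl)^*\alpha_g^j(d_j(h,l))^*d_j(g,h)\,v(g,h)\,d_j(gh,l)\approx v(g,h).
\]
Put $w^j_g=\iota_n(F^j_g)$, using the maps $\iota_n$ for $x_j$, with $n$ large depending on $j$. By (T1), (T2) and dominated convergence, $w^j\cdot x_j\to x'$.
\end{proof}

\begin{lemma}\label{micro}
For every neighborhood $\mathcal V$ of $1$ in $\mathcal G$, there is a neighborhood $O$ of $x$ with $O\cap\mathcal Ux\subseteq\mathcal Vx$.
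\end{lemma}

\begin{proof}
Suppose that $w^j\cdot x\to x$. It suffices to show that $w^j\cdot x\in\mathcal Vx$ for some $j$. Passing to a subsequence, we may assume convergence almost everywhere. Then $(w^j_g)_j$ is centralizing for almost all $g$, and $w^j_g\alpha_g(w^j_h)\approx w^j_{gh}$. Let $F^j(y)=w^j_y$. Then
\[
\big(w^j_g\,\widehat\alpha_g(F^j)F^{j*}\big)(y)=w^j_g\,\alpha_g(w^j_{g^{-1}y})\,w_y^{j*}\approx1 .
\]
Put $z_j=\iota_n(F^j)$ with $n$ large depending on $j$. By (T2), $\Ad z_j\to\id$. By (T1), the elements $\tilde w^j_g=w^j_g\alpha_g(z_j)z_j^*$ tend to $1$ in $\mathcal U$. The automorphism $\Ad z_j$ acts on $x$ in the same way as the element $(z_j\alpha_g(z_j^*))_g$ of $\mathcal U$. Hence $w^j\cdot x=(\tilde w^j\Ad z_j)\cdot x$, and $\tilde w^j\Ad z_j\to1$ in $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unique}]
Choose lifts $x=(\alpha,u)$ and $x'=(\beta,v)$ with the same scalar cocycle. By Lemma~\ref{dense}, the orbits $\mathcal Ux$ and $\mathcal Ux'$ have the same closure. Fix complete metrics on $\mathcal G$ and $X$. We construct $a_n,a_n'\in\mathcal G$ and open sets $O_1\supseteq O_1'\supseteq O_2\supseteq\cdots$ with diameters tending to zero. We require that $a_nx\in O_n\cap\mathcal Ux$, and that every point of $O_n\cap\mathcal Ux$ has the form $ax$ with $a$ within $2^{-n}$ of $a_n$. We require the same for the primed objects.

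Start with $a_1=1$ and obtain $O_1$ from Lemma~\ref{micro}. Given $O_n$, choose a point of $O_n\cap\mathcal Ux'$. It has the form $a'_nx'$, and for $n>1$ we can take $a_n'$ within $2^{-(n-1)}$ of $a'_{n-1}$, since $O_n\subseteq O'_{n-1}$. Lemma~\ref{micro} at this point gives $O_n'\subseteq O_n$. Exchanging the roles of $x$ and $x'$ gives $a_{n+1}$ and $O_{n+1}$.

The two sequences converge to elements $a,a'\in\mathcal G$ with $ax=a'x'$. So there is $\vartheta\in\Aut(A)$ such that $\vartheta\alpha_g\vartheta^{-1}=\beta_g$ in $\Out(A)$ for almost all $g$. These $g$ form a conull subgroup, which is all of $K$.
\end{proof}

\begin{thebibliography}{BCSS07}
\small

\bibitem[Ara76]{Ara} H.~Araki, Relative entropy of states of von Neumann algebras, \emph{Publ. RIMS} 11 (1976).

\bibitem[BCSS07]{BCSS} J.~C.~Baez, A.~S.~Crans, D.~Stevenson and U.~Schreiber, From loop groups to 2-groups, \emph{Homology Homotopy Appl.} 9 (2007).

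\bibitem[BK26]{BK} M.~Bischoff and P.~Karmakar, Anomalies for compact simple Lie groups via $G$-kernels for loop group nets, arXiv:2610.23321.

\bibitem[Con76]{Con76} A.~Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976).

\bibitem[Con77]{Con77} A.~Connes, Periodic automorphisms of the hyperfinite factor of type II$_1$, \emph{Acta Sci. Math. (Szeged)} 39 (1977).

\bibitem[CT77]{CT} A.~Connes and M.~Takesaki, The flow of weights on factors of type III, \emph{T\^ohoku Math. J.} 29 (1977).

\bibitem[EK97]{EK} D.~E.~Evans and A.~Kishimoto, Trace scaling automorphisms of certain stable AF algebras, \emph{Hokkaido Math. J.} 26 (1997).

\bibitem[GS26]{GS} S.~Gir\'on Pacheco and G.~Szab\'o, Classification of anomalous actions of finite groups with the Rokhlin property, arXiv:2608.09517.

\bibitem[Hen16]{Hen} A.~Henriques, The classification of chiral WZW models by $H^4_+(BG,\Z)$, arXiv:1602.02968.

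\bibitem[HLS81]{HLS} R.~H\o egh-Krohn, M.~B.~Landstad and E.~St\o rmer, Compact ergodic groups of automorphisms, \emph{Ann. of Math.} 114 (1981).

\bibitem[HM26]{HM} C.~Houdayer and A.~Marrakchi, The classification of flows on II$_1$ factors and Connes' bicentralizer problem, arXiv:2609.11462.

\bibitem[Jon80]{Jon} V.~F.~R.~Jones, Actions of finite groups on the hyperfinite type II$_1$ factor, \emph{Mem. Amer. Math. Soc.} 237 (1980).

\bibitem[KLW23]{KLW} P.~Kristel, M.~Ludewig and K.~Waldorf, A representation of the string 2-group, arXiv preprint, August 2023.

\bibitem[KST92]{KST} Y.~Kawahigashi, C.~E.~Sutherland and M.~Takesaki, The structure of the automorphism group of an injective factor and the cocycle conjugacy of discrete abelian group actions, \emph{Acta Math.} 169 (1992).

\bibitem[Mar25]{Mar} A.~Marrakchi, Kadison's problem for type III subfactors and the bicentralizer conjecture, \emph{Invent. Math.} 239 (2025).

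\bibitem[MT07]{MT07} T.~Masuda and R.~Tomatsu, Classification of minimal actions of a compact Kac algebra with amenable dual, \emph{Comm. Math. Phys.} 274 (2007).

\bibitem[MT10]{MT10} T.~Masuda and R.~Tomatsu, Classification of minimal actions of a compact Kac algebra with amenable dual on injective factors of type III, \emph{J. Funct. Anal.} 258 (2010).

\bibitem[MT16]{MT16} T.~Masuda and R.~Tomatsu, Rohlin flows on von Neumann algebras, \emph{Mem. Amer. Math. Soc.} 244 (2016).

\bibitem[Nis26]{Nis} T.~Nishihara, Compact group Rohlin actions and $G$-kernels on von Neumann algebras, arXiv:2601.22941.

\bibitem[Ocn85]{Ocn} A.~Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.

\bibitem[PR94]{PR} R.~J.~Plymen and P.~L.~Robinson, \emph{Spinors in Hilbert space}, Cambridge Univ. Press, 1994.

\bibitem[PS86]{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford Univ. Press, 1986.

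\bibitem[RvD77]{RvD} M.~A.~Rieffel and A.~van Daele, A bounded operator approach to Tomita--Takesaki theory, \emph{Pacific J. Math.} 69 (1977).

\bibitem[ST04]{ST} S.~Stolz and P.~Teichner, What is an elliptic object?, in \emph{Topology, geometry and quantum field theory}, Cambridge Univ. Press, 2004.

\bibitem[Sut80]{Sut} C.~E.~Sutherland, Cohomology and extensions of von Neumann algebras II, \emph{Publ. RIMS} 16 (1980).

\bibitem[WW15]{WW} F.~Wagemann and C.~Wockel, A cocycle model for topological and Lie group cohomology, \emph{Trans. Amer. Math. Soc.} 367 (2015); arXiv:1110.3304.

\end{thebibliography}

\end{document}
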